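# Boundary-weighted spanning forests, martingales, and SLE₈(ρ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spanning forests of a square lattice domain in which one tree is attached to a wired boundary arc, while every other tree touches a marked part of the free arc and carries a weight $y$. This is the boundary loop model of Jacobsen and Saleur at bulk loop weight zero. We prove their prediction for its interface: in any simply connected domain, the driving function converges to that of $\mathrm{SLE}_8(\rho)$ with $\rho=\frac4\pi\arctan y$. If the interface is conditioned to avoid the marked arc, the limit is $\mathrm{SLE}_8(4-\rho)$. An oriented version of the model realizes all force point weights in $(-2,2)\cup(2,6)$. The martingales in the proof are ratios of discrete partition functions, which we express through a random walk with oblique reflection.

## 1. Introduction

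The Peano curve of a uniform spanning tree (UST) with one wired and one free boundary arc converges to $\mathrm{SLE}_8$ [LSW04]. Jacobsen and Saleur [JS08] predicted that the free and wired conditions belong to a continuous family of conformally invariant boundary conditions, obtained by giving a separate weight to the loops that touch the boundary. The main result of this article, Theorem 2.1, proves this prediction for the spanning tree interface, for every boundary weight.

In [JS08], bulk loops have weight $2\cos\vartheta$ and boundary loops have weight $y=\sin((r+1)\vartheta)/\sin(r\vartheta)$. The predicted conformal weight is $h_{r,r}$ without an interface, $h_{r,r+1}$ with one interface that touches the boundary, and $h_{r,r-1}$ with one that may not. By the usual dictionary [Kyt06], the two interfaces should converge to $\mathrm{SLE}_\kappa(\rho)$ and $\mathrm{SLE}_\kappa(\kappa-4-\rho)$, where $\rho=(1-r)(\kappa-4)/2$. For spanning trees we have $\vartheta=\pi/2$ and $\kappa=8$, so $y=\cot(r\pi/2)$ and $\rho=\frac4\pi\arctan y$. We prove both statements.

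The case $y=0$ is due to Lawler, Schramm and Werner [LSW04]. Its extensions [HLW, LPW25, BL] concern alternating free and wired arcs, which give only a discrete set of boundary exponents. The recent convergence theorem for random-cluster interfaces [OAI26] also concerns free and wired arcs. In physics, special boundary weights were solved on a strip in [PRT14], and fully oriented boundaries, corresponding to $y=\pm\infty$, were studied in [Rue07]. A continuous family of $\mathrm{SLE}_4(\rho)$ limits is known for the discrete Gaussian free field [SS09]. We know of no earlier convergence result for the present model with $y\neq0$.

Our method for the conditioned interface (Theorem 2.2) comes from Karrila's work on multiple UST branches [Kar20]. There, ratios of discrete partition functions serve both as martingales and as the weights of a discrete Girsanov transform, and their convergence is reduced to the boundary behaviour of discrete harmonic functions. The new input here is that a weight on boundary trees is exactly a drift along the boundary in Wilson's algorithm. The resulting reflection angle does not depend on the shape of the boundary, so no boundary regularity is needed. The relation between SLE, Schwarz–Christoffel maps and oblique reflection goes back to Dubédat [Dub03, Dub04]. Our treatment of collisions with the force point is in the spirit of [HK13, KS19].

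We prove convergence of driving functions for all times, including through collisions with the weighted arc. We do not prove convergence in the uniform topology on curves, and we do not treat nonzero bulk loop weights.

**Organization.** Section 2 states the results. Section 3 constructs the discrete martingales, Section 4 gives their limits, and Section 5 proves the main theorem. Section 6 treats the conditioned interface. The discrete harmonic analysis is carried out in Appendix A.

## 2. Setup and statement

### 2.1. Forests, trees and their interfaces

A *corner* is a segment joining a vertex of $\delta\mathbb Z^2$ to one of the four nearest dual vertices. The corners cut the plane into square *tiles*, whose diagonals are a primal edge and its dual.

A *Dobrushin domain* is a Jordan domain $\Lambda$ whose boundary consists, counterclockwise, of a corner $a$, a simple dual path $\beta$ (the free arc), a corner $b$, and a simple primal path $\alpha$ (the wired arc). Let $\mathcal G$ be the graph of the primal edges that lie in $\Lambda$ apart from their endpoints. The vertices in $\Lambda$ are called *interior*. For trees and forests of $\mathcal G$, the vertices of $\alpha$ count as a single root.

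List, from $a$ to $b$, the corners in $\overline\Lambda$ that have an endpoint on $\beta$. After merging consecutive repetitions, their primal endpoints form a nearest-neighbour walk $v_0,\dots,v_m$, the *boundary walk*. The step $v_i\to v_{i+1}$ has a vertex $f_i$ of $\beta$ on its right. Fix $0\le\ell<m$. The steps with $i\ge\ell$ are the *weighted steps*, and $v_\ell,\dots,v_{m-1}$ form the *weighted arc*. We put $c=f_\ell$.

**The forest model** ($y\ge0$). Consider the spanning forests $F$ of $\mathcal G$ in which every component, except that of the root, contains a vertex of the weighted arc. Sample $F$ with probability proportional to $y^{k(F)}$, where $k(F)$ is the number of non-root components. The *interface* $\gamma^F$ is the contour of the root component. It is a simple polygonal path from $a$ to $b$ through midpoints of corners, with that component on its left.

**The tree model** ($y\in\mathbb R$). Give every oriented edge the weight $w=1$, with the following exceptions for $\ell\le i<m$:
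$$w(v_i,v_{i+1})=1+y\quad\text{if }y\ge0,\qquad\qquad w(v_{i+1},v_i)=1+|y|\quad\text{if }y<0 .$$
Orient spanning trees towards the root, and sample a tree $T$ with probability proportional to the product of its edge weights. Denote this law by $\mathbb P$. The contour of $T$ is the *Peano curve* $\gamma$. The path in $T$ from a vertex to $\alpha$ is its *branch*.

### 2.2. Loewner evolutions and SLE

A simple curve from $0$ in the upper half-plane $\mathbb H$ is parametrized so that its mapping-out functions satisfy $g_t(z)=z+2t/z+O(z^{-2})$. Then $\partial_tg_t=2/(g_t-W_t)$, where $W$ is the driving function; see [Law05]. We use the topology of locally uniform convergence for driving functions.

For $\rho>-2$, the driving function of $\mathrm{SLE}_8(\rho)$ with force point $V_0\ge0$ is given by $W_0=0$ and
$$dW_t=\sqrt8\,dB_t+\frac{\rho\,dt}{W_t-V_t},\qquad dV_t=\frac{2\,dt}{V_t-W_t}.\tag{2.1}$$
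Here $(V-W)/\sqrt8$ is a Bessel process of dimension $1+(\rho+2)/4$.

### 2.3. The main result and some consequences

Fix $y$, and put
$$\nu=\tfrac1\pi\arctan y\in(-\tfrac12,\tfrac12),\qquad \rho=4\nu .$$
Let $\Lambda=\Lambda^\delta$ be Dobrushin domains with weighted arcs and mesh $\delta\to0$. Let $\phi=\phi_\delta:\Lambda\to\mathbb H$ be conformal maps that send the midpoints of $a$ and $b$ to $0$ and $\infty$. Assume that $\phi^{-1}$ converges locally uniformly to a conformal map, and that $\phi(c)\to V_0\in[0,\infty)$. This is Carathéodory convergence with marked prime ends.

**Theorem 2.1.** *For every $y\in\mathbb R$, the driving function of $\phi(\gamma)$ converges weakly to that of $\mathrm{SLE}_8(\rho)$ with force point $V_0$. For $y\ge0$, the same holds for $\phi(\gamma^F)$.*

Let $E$ be the event that the branch from $v_\ell$ ends with the *last step* $v_{m-1}\to v_m$. Let $E^F$ be the event that the root component of $F$ avoids the weighted arc.

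**Theorem 2.2.** *Assume $V_0>0$ and $\mathbb P[E]>0$. Conditionally on $E$, the driving function of $\phi(\gamma)$ converges weakly to that of $\mathrm{SLE}_8(4-\rho)$ with force point $V_0$. For $y>0$, the same holds for $\phi(\gamma^F)$ conditionally on $E^F$.*

The proof also yields an analogue of Cardy's formula. Let $d$ be the midpoint of an edge of $\alpha$. It divides $\alpha$ into an arc $A_0$ adjacent to $a$ and an arc $A_1$ adjacent to $b$.

**Theorem 2.3.** *Let $y\ge0$ and $\phi(d)\to x\in(-\infty,0)$, and put $\lambda=V_0/(V_0-x)$. The probability that $F$ contains no path from the weighted arc to $A_0$ tends to*
$$\frac1\pi\int_0^\lambda s^{-1/2}(\lambda-s)^{-\nu}(1-s)^{\nu-1/2}\,ds .$$

When $\ell=0$, reversing $\gamma$ and reflecting the domain changes $y$ to $-y$. This agrees with the time reversal rule $\rho\mapsto-\rho$ for $\mathrm{SLE}_8(\rho)$ in [MS17].

## 3. The combinatorial model

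The Peano curve is the contour both of $T$ and of the dual tree. It crosses every corner exactly once, in an order $a=a_0,a_1,\dots$, and it has the following properties.

- **(P1)** The corners with an endpoint on $\beta$ are crossed in their order along $\beta$.
- **(P2)** If $v\to v'$ is an edge of $T$, the corners at $v$ and at its descendants are crossed in a single excursion, which starts and ends alongside this edge.
- **(P3)** The corners at vertices whose branches end on $A_0$ precede those at vertices whose branches end on $A_1$.

In particular, if the branch from $v_i$ ends on $A_1$, then so does the branch from each $v_j$ with $j>i$. If the branch from $v_i$ ends with the last step, then so does the branch from each $v_j$ with $i<j<m$.

### 3.1. From trees to forests

**Lemma 3.1.** *Let $y\ge0$. Mark each weighted step that is an oriented edge of $T$, independently with probability $y/(1+y)$, and delete the marked edges. The result has the law of $F$. In this coupling:*

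1. *$\gamma^F$ is obtained from $\gamma$ by skipping the excursions around the subtrees that hang from marked edges;*
2. *$E^F$ occurs if and only if $E$ occurs and the last step is marked;*
3. *$F$ joins the weighted arc to $A_0$ if and only if the branch from $v_\ell$ ends on $A_0$.*

*Proof.* A tree with $k$ marks has weight $y^k$. It therefore suffices to show that deletion is a bijection from marked trees to admissible forests.

Given a forest and a non-root component $C$, let $i(C)$ be the largest index with $v_{i(C)}\in C$. Then $\ell\le i(C)<m$. Add the marked edge $v_{i(C)}\to v_{i(C)+1}$ for each $C$. Following these edges increases $i(C)$ strictly, until the root component is reached. Hence we obtain a marked tree.

Conversely, let $v_i\to v_{i+1}$ be a marked edge of a tree. The excursion around the descendants of $v_i$ ends when $\gamma$ passes from the corner $(v_i,f_i)$ to $(v_{i+1},f_i)$. By (P1), no $v_j$ with $j>i$ is equal to $v_i$ or descends from it. Thus $i=i(C)$ for the component $C$ of $v_i$, and the two maps are inverse to each other.

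Claim 1 follows from (P2). The branch from $v_\ell$ first enters the root component of $F$ at some $v_j$ with $j\ge\ell$, and if $j>\ell$ it does so through a marked step. Together with the monotonicity noted after (P3), this gives claims 2 and 3. ∎

### 3.2. Discrete harmonic functions

Let $Z$ be the total weight of all trees. Define two ratios of partition functions:
$$u(v)=\frac{Z(\text{the branch from $v$ ends on }A_1)}{Z},\qquad h(v)=\frac{Z(\text{the branch from $v$ ends with the last step})}{Z}.$$
On $\alpha$ we have $u=\mathbf 1_{A_1}$ and $h=0$. By the monotonicity above,
$$u(v_0)\le\dots\le u(v_m),\qquad h(v_0)\le\dots\le h(v_{m-1}).\tag{3.1}$$

By *the chain* we mean the Markov chain that jumps from an interior vertex $v$ to $v'$ with probability proportional to $w(v,v')$, and is absorbed on $\alpha$. By Wilson's algorithm [Wil96], a branch is a loop-erasure of the chain. So $u$ is harmonic for the chain. The function $h$ is harmonic except for a positive source at $v_{m-1}$.

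Write $\nabla_e$ for the difference along an edge $e$. Summation by parts gives, for every $\chi$ that vanishes on $\alpha$,
$$\sum_{e\in\mathcal G}\nabla_eu\,\nabla_e\chi=y\sum_{i=\ell}^{m-1}\chi(v_{i^*})\big(u(v_{i+1})-u(v_i)\big).\tag{3.2}$$
Here $i^*=i$ if $y\ge0$, and $i^*=i+1$ if $y<0$. The same identity holds for $h$ if also $\chi(v_{m-1})=0$.

### 3.3. Discrete martingales

Let $\mathcal F_n$ be generated by $a_0,\dots,a_n$. The corner $a_n$, the branch from its primal endpoint to $\alpha$, and the dual branch from its dual endpoint to $\beta$ together form a crosscut of $\Lambda$. Let $\Lambda_n$ be the side of this crosscut adjacent to $b$. It is a Dobrushin domain with marked corners $a_n$ and $b$, and it is the region not yet visited by $\gamma$.

Let $\ell_n$ be the least $i\ge\ell$ such that the corner $(v_i,f_i)$ is not among $a_0,\dots,a_{n-1}$. Put $c_n=f_{\ell_n}$. By (P1), the steps $i\ge\ell_n$ are the final steps of the boundary walk of $\Lambda_n$, and we take them as its weighted steps. Denote the functions $u$ and $h$ of $\Lambda_n$ by $u_n$ and $h_n$.

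**Proposition 3.2.** *Given $\mathcal F_n$, the part of $T$ in $\Lambda_n$ follows the tree model of $\Lambda_n$. Consequently:*

1. *$u_n(v)$ is a martingale as long as $v$ and $d$ belong to $\overline{\Lambda_n}$;*
2. *if $\tau$ is a stopping time with $\ell_\tau=\ell$, at which the last step is still unexplored, then*
$$\frac{d\,\mathbb P[\,\cdot\mid E]}{d\,\mathbb P}\bigg|_{\mathcal F_\tau}=\frac{h_\tau(v_\ell)}{h_0(v_\ell)} .\tag{3.3}$$

*Proof.* Any spanning tree of $\Lambda_n$ completes the explored configuration, and the completion does not change the orientation of the explored edges. The curve has entered the tile of every weighted step with $i<\ell_n$, so the edges of these steps are not in the graph of $\Lambda_n$. Hence the weights factorize as claimed.

It follows that $u_n(v)$ is the conditional probability that the branch from $v$ ends on $A_1$. Likewise, $h_\tau(v_\ell)=\mathbb P[E\mid\mathcal F_\tau]$. ∎

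Formula (3.3) is the discrete Girsanov transform of [Kar20] for the present model.

## 4. Observable convergence results

### 4.1. Convergence of discrete harmonic objects

For real $x<W\le V$, define holomorphic functions on $\mathbb H$ by
$$\Phi_{x,W,V}(z)=-\frac i\pi\int_W^z\Big(\frac{x-W}{s-W}\Big)^{1/2}\Big(\frac{x-V}{s-V}\Big)^{\nu}\frac{ds}{s-x},$$
$$H_{W,V}(z)=e^{i\pi\nu}\int_W^z(s-W)^{-1/2}(s-V)^{-\nu}\,ds .$$
In $\Phi$ the two powers equal $1$ at $s=x$. In $H$ the branches are principal.

**Theorem 4.1.** *Let $\Lambda^{(k)}$ be Dobrushin domains with weighted arcs and mesh tending to zero. Let $\psi_k:\Lambda^{(k)}\to\mathbb H$ be conformal maps that send the midpoint of $b$ to $\infty$ and whose inverses converge locally uniformly to a conformal map. Assume $\psi_k(a)\to W$ and $\psi_k(c)\to V\in[W,\infty)$.*

*(i) If $\psi_k(d)\to x<W$, then $u-\operatorname{Re}\Phi_{x,W,V}\circ\psi_k\to0$, uniformly over the vertices whose images stay away from $x$.*

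*(ii) Let $o_k$ be vertices whose images converge to a point of $\mathbb H$. For every $r$ there is $C_r$ such that, for large $k$,*
$$h(v)\le C_r\,h(o_k)\qquad\text{whenever }|\psi_k(v)|\le r .$$
*If $N_k>0$ and $N_k\ge h(o_k)$, then every subsequence has a further subsequence along which $h/N_k-C\operatorname{Re}H_{W,V}\circ\psi_k\to0$ for some constant $C\ge0$. The convergence is uniform over vertices with bounded images.*

The proof is in Appendix A. We shall often use the following consequence of the Beurling estimate [Law05, Chapter 3].

**(B)** If the inverses of conformal maps $\psi_k:D_k\to\mathbb H$ converge locally uniformly to a conformal map, then connected subsets of $D_k$ with diameter tending to zero have images with spherical diameter tending to zero, uniformly.

*Proof of Theorem 2.3.* By Lemma 3.1, the probability equals $u(v_\ell)$. By Theorem 4.1(i), it tends to $\operatorname{Re}\Phi_{x,0,V_0}(V_0)$. The change of variable $s\mapsto s/(s-x)$ gives the stated integral. ∎

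### 4.2. The explored domains

Let $g_t$ and $W_t$ be the Loewner chain and driving function of $\phi(\gamma)$. Let $t_n$ be the time at which the curve crosses $a_n$, and put
$$V_t=g_t(\phi(c_n))\quad\text{for }t_n\le t<t_{n+1},\qquad X_t=V_t-W_t>0 .$$

Fix $K$, and let $\sigma$ be the first $n$ such that $t_n\ge K$ or $\sup_{t\le t_n}|W_t|\ge K$. By the standard diameter bound for Loewner hulls and (B), the explored region up to $\sigma$ stays in $\{|\phi|<R_0\}$ for some $R_0=R_0(K)$. In particular, $W$ and $V$ are bounded up to $\sigma$.

From now on, $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly over all realizations and all $n\le\sigma$. Let $\tilde g_n:\phi(\Lambda_n)\to\mathbb H$ be the conformal map with $\tilde g_n(z)-z\to0$ at infinity, and put $\psi_n=\tilde g_n\circ\phi$.

**Lemma 4.2.**

*(i) During each step of $\gamma$, the time, $W$ and $V$ change by $o(1)$. The process $V$ is nondecreasing, and*
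$$\int_0^tX_{s-}\,dV_s=2t+o(1).\tag{4.1}$$

*(ii) We have $\tilde g_n=g_{t_n}+o(1)$ on compact subsets of $\{|z|>R_0\}$. Moreover, $\psi_n(a_n)=W_{t_n}+o(1)$ and $\psi_n(c_n)=V_{t_n}+o(1)$.*

*(iii) If $\gamma^F$ crosses $a_n$, then its capacity time and driving value at that moment are $t_n+o(1)$ and $W_{t_n}+o(1)$.*

*Proof.* (i) The increments are small by (B). Between the jumps of $V$, Loewner's equation gives $X\,dV=2\,dt$. A jump moves $c_n$ forward along $\beta$. At that moment, both the old and the new point are joined to the tip by paths of length $O(\delta)$ that avoid the curve. Hence $X=o(1)$ just before and just after the jump. Since $V$ is bounded, (4.1) follows.

(ii) Each point of the primal branch bounding $\Lambda_n$ is joined to the left side of the curve by a segment of length at most $\delta$. The same holds for the dual branch and the right side. By (B), the map $g_{t_n}\circ\phi$ sends the boundary arcs $(b,a_n)$, $(a_n,c_n)$ and $(c_n,b)$ of $\Lambda_n$ into $o(1)$-neighbourhoods of $(-\infty,W_{t_n}]$, $[W_{t_n},V_{t_n}]$ and $[V_{t_n},\infty)$, respectively.

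Thus $\tilde g_n\circ g_{t_n}^{-1}$ maps out a bounded hull of height $o(1)$, and so tends to the identity. By conformal invariance of Brownian motion, the harmonic measures of the three arcs differ by $o(1)$ from those of the three intervals. This locates $\psi_n(a_n)$ and $\psi_n(c_n)$.

(iii) Up to $a_n$, the curve $\gamma^F$ lies outside $\Lambda_n$. It also runs alongside both branches bounding $\Lambda_n$. Indeed, the primal branch belongs to the root component. The dual branch was explored after the last skipped excursion, because that excursion ended at a corner attached to $\beta$. The argument for (ii) therefore applies to $\gamma^F$, with the same map $\tilde g_n$. ∎

The maps $\tilde g_n^{-1}$ form a normal family. Hence, along any sequence of meshes, realizations and times $n\le\sigma$, a subsequence of the domains $\Lambda_n$ satisfies the hypotheses of Theorem 4.1. Arguing by contradiction, we obtain
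$$u_n(v)=\operatorname{Re}\Phi_{g_{t_n}(x),W_{t_n},V_{t_n}}\big(g_{t_n}(\phi(v))\big)+o(1).\tag{4.2}$$
This holds whenever $\phi(d)\to x<-R_0$ and $\phi(v)$ stays in a compact subset of $\mathbb H\cap\{|z|>R_0\}$.

## 5. Proof of the main theorem

### 5.1. Polynomial martingales

Put $p_t=\frac12W_t+\nu V_t$.

**Proposition 5.1.** *There are martingales $A_n$ and $A_n'$, stopped at $\sigma$, such that*
$$A_n=p_{t_n}+o(1),\qquad A_n'=p_{t_n}^2-2t_n+o(1).$$

*Proof.* The complex derivative of a harmonic function at a point is a fixed linear functional of its values on a small circle. Apply this functional to the martingales $u_n$ and use (4.2). After multiplying by a constant, we obtain a martingale within $o(1)$ of
$$M(z,x)=g'(z)\,\frac{z-x}{g(z)-g(x)}\left(\frac{z\,(g(x)-W)}{x\,(g(z)-W)}\right)^{1/2}\left(\frac{z\,(g(x)-V)}{x\,(g(z)-V)}\right)^{\nu}.$$
Here $g$, $W$ and $V$ are evaluated at time $t=t_n$.

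Take $(z,x)$ to be $R$ times one of $(i,-1)$, $(2i,-1)$, $(i,-2)$, with $R$ large. Up to errors $O(R^{-3})$,
$$g'(z)=1-\frac{2t}{z^2},\qquad \frac{g(z)-g(x)}{z-x}=1-\frac{2t}{zx},\qquad \log\frac{g(z)-W}{z}=-\frac Wz+\frac{2t-W^2/2}{z^2}.$$
The last expansion also holds with $x$ in place of $z$, or $V$ in place of $W$. Write $\xi=1/z-1/x$ and $\xi'=1/z+1/x$, and put $q=\frac14W^2+\frac\nu2V^2-(2+2\nu)t$. Then
$$\log M=p\,\xi-t\,\xi^2+q\,\xi\xi'+O(R^{-3}),$$
and therefore
$$\frac{M-1}{\xi}=p+\tfrac12(p^2-2t)\,\xi+q\,\xi'+O(R^{-2}).$$

The three vectors $(1,R\xi,R\xi')$ are linearly independent and do not depend on $R$. So deterministic linear combinations of the three martingales approximate $p$ and $p^2-2t$, with error $O(R^{-1})+o(1)$. Take real parts, and let $R\to\infty$ sufficiently slowly as $\delta\to0$. ∎

### 5.2. Precompactness

We stop all processes at $t_\sigma$. For stopping times $\tau\le\tau'\le\sigma$, Proposition 5.1 gives
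$$\mathbb E\big[(A_{\tau'}-A_\tau)^2\big]=\mathbb E\big[A_{\tau'}^2-A_\tau^2\big]=2\,\mathbb E[t_{\tau'}-t_\tau]+o(1).$$
By Aldous's criterion [Ald78], the processes $p$ are tight. Their jumps are $o(1)$, so all limits are continuous.

Next, note that
$$X=(1+2\nu)V-2p\ge0,\qquad 1+2\nu>0.\tag{5.1}$$
Suppose that on a time interval of length $s$ the process $V$ increases by $\eta$, while $p$ oscillates by at most $(1+2\nu)\eta/8$. Then $X\ge(1+2\nu)\eta/4$ during the second half of this increase. By (4.1),
$$s\ge(1+2\nu)\eta^2/16-o(1).$$
Hence $V$, and with it $W=2p-2\nu V$, is tight with continuous limits.

### 5.3. Identification via martingales

Take a joint subsequential limit of $(W,V,t_\sigma)$, and denote it by $(W,V,S)$. Use the filtration generated by $(W_t,V_t,t\wedge S)$. By Proposition 5.1 and boundedness, $p_t$ and $p_t^2-2(t\wedge S)$ are martingales. Lévy's characterization gives $p_t=p_0+\sqrt2\,B_{t\wedge S}$ for a Brownian motion $B$.

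Identity (4.1) passes to the limit and gives $X\,dV=2\,dt$ on $[0,S]$. Thus the set $\{X=0\}$ has zero Lebesgue measure, and
$$dV_t=\frac{2\,dt}{X_t}+dL_t ,$$
where $L$ is nondecreasing and grows only on $\{X=0\}$. In particular, $\int_0^Sdt/X_t<\infty$.

We claim that $L=0$. By (5.1), $X$ is a nonnegative continuous semimartingale with $d\langle X\rangle=8\,dt$. Let $\mathcal L^r$ be its local time at level $r$ up to time $S$. By [RY99, Theorem VI.1.7], $\mathcal L^r$ is right-continuous in $r$, and $\mathcal L^0=2(1+2\nu)L_S$. The occupation time formula gives
$$\int_0^\infty\mathcal L^r\,\frac{dr}r=8\int_0^S\frac{dt}{X_t}<\infty .$$
This forces $\mathcal L^0=0$, which proves the claim.

It follows that, up to time $S$,
$$dW=2\,dp-2\nu\,dV=\sqrt8\,dB+\frac{4\nu\,dt}{W-V},\qquad dX=\frac{2+4\nu}{X}\,dt-\sqrt8\,dB .$$
So $X^2/8$ solves the squared Bessel equation of dimension $\frac32+\nu$, which has pathwise uniqueness. Hence $(W,V)$ is the process (2.1) with $\rho=4\nu$, up to time $S$.

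At time $S$ we have either $S=K$ or $\sup_{t\le S}|W_t|=K$. Letting $K\to\infty$ therefore proves the convergence for $\gamma$.

For $\gamma^F$, use the coupling of Lemma 3.1. The steps of $\gamma^F$ are small by (B). By Lemma 4.2(iii) and the tightness of $W$, the two driving functions are locally uniformly close in probability. This completes the proof of Theorem 2.1. ∎

## 6. An analogous result for the conditioned interface

Assume $V_0>0$ and $\mathbb P[E]>0$. Fix $\varepsilon\in(0,V_0)$, and let $\tau$ be the minimum of $\sigma$ and the first $n$ with $X_{t_n}\le\varepsilon$. The index $\ell_n$ changes only when $X=o(1)$, so $\ell_\tau=\ell$ for small $\delta$.

The probability of $E$ tends to zero, so Theorem 2.1 alone does not determine the conditioned law. We need the limit of the Girsanov weight (3.3).

**Proposition 6.1.** *Uniformly for $n\le\tau$,*
$$\frac{h_n(v_\ell)}{h_0(v_\ell)}=\Big(\frac{X_{t_n}}{V_0}\Big)^{1/2-\nu}+o(1).$$

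*Proof.* It suffices to consider a sequence of realizations and times along which $\tilde g_n$, $W_{t_n}$ and $V_{t_n}$ converge, say to $g$, $W$ and $V$. Let $o$ be the vertex nearest to $\phi^{-1}(i(R_0+1))$, and put $N=h_0(o)+h_n(o)$. We have $h_0(v_\ell)=\mathbb P[E]>0$, so $N>0$ by Theorem 4.1(ii).

Apply that theorem in both $\Lambda$ and $\Lambda_n$. Along a subsequence, in the coordinate $z=\phi(v)$,
$$h_0/N\to C_0\operatorname{Re}H_{0,V_0}(z),\qquad h_n/N\to C\operatorname{Re}H_{W,V}(g(z)).$$
The constants $C_0$ and $C$ are not both zero, since the two functions sum to $1$ at $o$.

In the region $\{|\phi|>R_0+1\}$ the two chains coincide, and $h_0$ and $h_n$ have the same source. So $h_0-h_n$ is harmonic there and vanishes on $\alpha$. By the maximum principle and the bound in Theorem 4.1(ii), $(h_0-h_n)/N$ is uniformly bounded in this region.

On the other hand, let $z=is$ with $s\to\infty$. Both $\operatorname{Re}H_{0,V_0}(z)$ and $\operatorname{Re}H_{W,V}(g(z))$ are asymptotic to
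$$\frac{\cos(\pi/4+\pi\nu/2)}{1/2-\nu}\,s^{1/2-\nu},$$
which tends to infinity. Hence $C=C_0>0$.

Finally, evaluate both limits at $v_\ell$. With $\mathrm B$ denoting the beta function,
$$\operatorname{Re}H_{W,V}(V)=\mathrm B(\tfrac12,1-\nu)\,(V-W)^{1/2-\nu},$$
and the claim follows. ∎

*Proof of Theorem 2.2.* Section 5 applies with $\tau$ in place of $\sigma$. So under $\mathbb P$, any subsequential limit $(W,V,S)$ of the stopped process solves (2.1) up to time $S$. By (3.3) and Proposition 6.1, the conditioned laws converge along the same subsequence to this limit weighted by $D_S$, where
$$D_t=(X_t/V_0)^{1/2-\nu}.$$
Up to time $S$, the process $D$ is bounded, and Itô's formula gives
$$dD=-\sqrt8\,(\tfrac12-\nu)\,\frac{D}{X}\,dB .$$
By Girsanov's theorem, the weighting adds $(4-8\nu)/(W-V)$ to the drift of $W$. The weighted process thus solves (2.1) with $4\nu+4-8\nu=4-\rho$ in place of $\rho$.

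The new Bessel dimension is $\frac52-\nu>2$, so $X$ never reaches zero. Letting $\varepsilon\to0$ and $K\to\infty$ removes the stopping.

For $y>0$, Lemma 3.1 shows that $T$ has the same law given $E^F$ as given $E$. The statement for $\gamma^F$ then follows from Lemma 4.2(iii), as in Section 5.3. ∎

## Appendix A. Proof of Theorem 4.1

Let $w_k$ denote either $u$ or $h/N_k$. Its *singular point* is $d$ in the first case and $b$ in the second.

In Steps 1–5 we compose $\psi_k$ with a Möbius map, so that the singular point goes to $\infty$. We keep the notation $\psi_k$ and identify vertices with their images. The points $a,c,b$ then converge to some $W\le V<U$, where $U=\infty$ in the case of $h$. The boundary values on $\alpha$ are $0$ to the left of $a$ and, in the case of $u$, equal to $1$ to the right of $b$.

In these steps we assume that the $w_k$ are uniformly bounded on bounded sets. This is clear for $u$. For $h$ it is proved in Step 6, which uses only part (i).

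**Step 1. Interpolation.** At each dual vertex, choose one corner in the closed domain. Give the dual vertex the value of $w_k$ at the other end of that corner. Split each full tile along its primal diagonal, and interpolate linearly on the resulting triangles and on the half-tiles along the boundary.

The Dirichlet integral over a triangle is at most a constant times $\sum(\nabla_ew_k)^2$. Here the sum runs over the edges of $\mathcal G$ or $\alpha$ that surround the dual vertices of that triangle.

The interpolation satisfies a maximum principle. From any point, we can move without decreasing the value to a vertex of its triangle, and then to a primal vertex. By harmonicity, we can continue along a lattice path on which $w_k$ is at least the starting value, until we reach $\alpha$ or the source $v_{m-1}$ of $h$. The same holds with the inequalities reversed.

**Step 2. A local energy bound.** An edge $e=vv'$ of $\mathcal G$ with both endpoints interior is at distance at least $\delta/2$ from the boundary of the domain. Koebe's distortion theorem gives
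$$|\psi_k(v)-\psi_k(v')|^2\le C\cdot\operatorname{area}\big(\psi_k(\text{tile of }e)\big).\tag{A.1}$$

Fix $\xi\in\mathbb R$. In a small disc around $\xi$, the boundary values on $\alpha$, if there are any, equal a constant $s$. Put $\bar w=w_k-s$, and let $\eta$ be a smooth cutoff supported in this disc and equal to $1$ near $\xi$. Use $\chi=\eta^2\bar w$ in (3.2), together with the identity
$$\nabla_e\bar w\,\nabla_e(\eta^2\bar w)=\big(\nabla_e(\eta\bar w)\big)^2-\bar w(v)\bar w(v')\,(\nabla_e\eta)^2 .$$

For large $k$, the last term vanishes on edges with an endpoint on $\alpha$. Its sum over the other edges is bounded, by (A.1). The right side of (3.2) is bounded as well, because the increments are nonnegative by (3.1) and telescope.

Thus $\sum_e(\nabla_ew_k)^2$ is bounded near $\xi$. By Step 1 and conformal invariance, so is the Dirichlet integral of the interpolation, viewed in $\mathbb H$.

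**Step 3. Equicontinuity.** By the length–area inequality, for small $\varepsilon$ there is a semicircle centred at $\xi$, with radius in $(\varepsilon,\sqrt\varepsilon)$, on which $w_k$ oscillates by at most $C/\sqrt{\log(1/\varepsilon)}$. If $\alpha$ meets the enclosed half-disc, then it contains an endpoint of the semicircle. By the maximum principle of Step 1, the same oscillation bound holds in the whole half-disc.

In the bulk, $w_k$ is harmonic for simple random walk, so subsequences converge together with their discrete gradients [CS11]. Altogether, a subsequence converges uniformly on compact subsets of $\mathbb H\cup\mathbb R$.

The limit $w$ is nonnegative, harmonic in $\mathbb H$, continuous up to $\mathbb R$, and of locally finite energy. It vanishes on $(-\infty,W]$, and in the case of $u$ it equals $1$ on $[U,\infty)$. By (3.1), it is nondecreasing on $\mathbb R$.

**Step 4. The boundary condition.** Let $\chi$ be smooth and compactly supported, with support meeting $\mathbb R$ only inside $(W,U)$. Use it as the test function in (3.2).

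On the left side, the edges with $\operatorname{Im}\psi_k\ge\varepsilon$ give a convergent Riemann sum. The other edges contribute $O(\sqrt\varepsilon)$, by the Cauchy–Schwarz inequality, Step 2 and (A.1).

The right side is a Stieltjes sum for the monotone function $w_k$. It converges by (B) and the uniform convergence in Step 3. We obtain
$$\int_{\mathbb H}\nabla w\cdot\nabla\chi=y\int_V^U\chi\,dw .\tag{A.2}$$

Let $f=w+iw^*$ be holomorphic in $\mathbb H$. By the Cauchy–Riemann equations, the left side of (A.2) equals $-\int_{\mathbb R}w^*\chi'$. Hence the trace of $w^*$ is constant on $(W,V)$, and the trace of $w^*-yw=\operatorname{Im}((1-iy)f)$ is constant on $(V,U)$.

By Schwarz reflection, $f$ extends analytically across these intervals, and also across the wired intervals. On $(V,U)$ we have $f'=(1+iy)\,\partial_xw$, where $\partial_x$ is the horizontal derivative.

**Step 5. Identification.** By the Herglotz representation, $w$ is the Poisson integral of its boundary values plus a multiple of $\operatorname{Im}z$. The boundary values are nondecreasing, so $\operatorname{Re}f'=\partial_xw\ge0$ in $\mathbb H$.

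If $\operatorname{Re}f'$ vanishes identically, then the condition on $(V,U)$ forces $f'=0$. Otherwise $\arg f'$ is a bounded harmonic function. Apart from isolated zeros of $f'$, its boundary values are as follows.

| Interval | $(-\infty,W)$ | $(W,V)$ | $(V,U)$ | $(U,\infty)$ |
|---|---|---|---|---|
| $\arg f'$ | $-\pi/2$ | $0$ | $\pi\nu$ | $\pi/2$ |

These values determine $f'$ up to a positive factor. In the case of $h$, we get $f'=CH'_{W,V}$ with $C\ge0$, as required. In the case of $u$, we get
$$f'(z)=iC\,(z-W)^{-1/2}(z-V)^{-\nu}(z-U)^{\nu-1/2}.$$
Integrating over a large semicircle, from the boundary value $1$ to the boundary value $0$, gives $C=1/\pi$. Undoing the Möbius map turns $f$ into $\Phi_{x,W,V}$, up to an imaginary constant. This proves part (i).

**Step 6. The bound on $h$.** We return to the coordinates of the theorem, and may assume $r>|W|+|V|$.

As $x\to-\infty$, the function $\Phi_{x,W,V}$ tends to zero on bounded sets, because $\nu<\frac12$. Choose $x<-r-2$ such that $\operatorname{Re}\Phi_{x,W,V}\le\frac14$ on $\{|z|\le r+1\}$, and choose $d$ accordingly. Then choose $s>r+2$ such that $\operatorname{Re}\Phi_{x,W,V}\ge\frac78$ on $[s,\infty)$.

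Call a vertex $v_i$ of the boundary walk *good* if $\psi_k(f_i)\in[s,s+1]$. By part (i), for large $k$, we have $u\ge\frac34$ at good vertices and $u\le\frac12$ on $\{|\psi_k|\le r+1\}$. By optional stopping, the chain started at a good vertex has probability at least $\frac12$ of being absorbed on $A_1$ without visiting $\{|\psi_k|\le r+1\}$.

Now let $|\psi_k(v)|\le r$ and $h(v)>0$. By the maximum principle, there is a path of interior vertices from $v$ to $v_{m-1}$ on which $h\ge h(v)$. Each trajectory described above, together with the corner $(v_i,f_i)$ at its start, contains a crosscut that separates $v$ from $v_{m-1}$ or passes through $v_{m-1}$. So the trajectory meets this path. Since $h$ is superharmonic, $h(v_i)\ge h(v)/2$ at every good vertex.

Finally, the chain started at $o_k$ is a simple random walk until it first visits $\alpha$ or the boundary walk. By the invariance principle and the discrete Beurling estimate [CS11], this first visit is at a good vertex with probability at least some $c_r>0$. Hence $h(o_k)\ge c_r\,h(v)/2$.

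This is the bound in part (ii). With it, Steps 1–5 apply to $h/N_k$, and the proof is complete. ∎
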